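\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[text={5.8in,9in},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\F{\mathbb F}
\newcommand\cs{\operatorname{cs}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cP{\mathcal P}

\title[ASL Graphs, Euclidean Sequences and Summands]{Almost Simple Linear Graphs, Euclidean Sequences and Summands of the Homology Cobordism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Karakurt and \c{S}avk computed the connected Heegaard Floer homology of two families of Brieskorn spheres bounding almost simple linear graphs. We compute it for all such spheres, in terms of the Euclidean algorithm. We then construct a homomorphism from the homology cobordism group to piecewise linear functions, using instanton Floer theory. It shows that any family of Brieskorn spheres $\Sigma(p,q,r)$ with positive Fintushel--Stern invariant and distinct products $pqr$ is a basis of a direct summand. In particular, Furuta's subgroup $\Z^\infty$ is a summand.
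\end{abstract}
\maketitle

\section{Introduction}

Furuta \cite{F90} and Fintushel and Stern \cite{FS90} used instantons to find subgroups $\Z^\infty$ in the homology cobordism group $\Theta^3_\Z$. Splitting off a subgroup requires homomorphisms to $\Z$. The first one is due to Fr{\o}yshov \cite{Fro02}, and the first infinite collection to Dai, Hom, Stoffregen and Truong \cite{DHST}. On a Brieskorn sphere, the latter homomorphisms are read from the monotone subroot of its graded root. This subroot was determined for three families bounding \emph{almost simple linear graphs}, that is, for three families of spheres $\Sigma(p,q,r)$ with $2\le p<q<r$ and
\begin{equation}\label{asl}
pq+pr-qr=1 .
\end{equation}
We call the spheres satisfying \eqref{asl} \emph{ASL spheres}.

\begin{theorem}[\cite{DHST} for $X_n$; \cite{KS22} for $Y_n$ and $Z_n$]\label{old}
Let
\begin{gather*}
X_n=\Sigma(2n+1,4n+1,4n+3),\\
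Y_n=\Sigma(2n+1,3n+2,6n+1),\qquad Z_n=\Sigma(2n+1,3n+1,6n+5).
\end{gather*}
The monotone subroot is $M(2n,0;n,n)$ for $Y_n$ with $n$ even, is $M(2n,0;n+1,n+1)$ for $Z_n$ with $n$ odd (read as $M(2,2)$ for $n=1$), and is $M(2n,0)$ in the other cases. Each of the three families generates a $\Z^\infty$ summand of $\Theta^3_\Z$.
\end{theorem}

In this article, we extend both halves of this theorem. For the first half, set $N=q+r$ and run the Euclidean algorithm on the vectors $(q,1)$ and $(r,-1)$: subtract the vector with the smaller first coordinate from the other one, and repeat until a first coordinate is zero. A tie may be broken either way. The vectors that occur form the \emph{Euclidean sequence}. Let $\cP$ consist of $(N,0)$ and the members of this sequence with even second coordinate. For $(x,y)\in\cP$, put
\begin{equation}\label{hrho}
h(x,y)=\frac{(N-|y|)^2-x^2}{4N},\qquad
\rho(x,y)=\min_{\substack{(x',y')\in\pm\cP\\ 0\le y'\le x}}\frac{(y-x')^2-(x-y')^2}{4N}.
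\end{equation}
Write $\F_{(a)}(k)$ for the module $\F[U]/U^k$ generated in degree $a$, where $\F=\Z/2$.

\begin{theorem}\label{main}
Let $Y=\Sigma(p,q,r)$ be an ASL sphere with $p$ odd. Let $(h_1,\rho_1),\dots,(h_m,\rho_m)$, with $h_1>\dots>h_m$, be the maximal elements of $\{(h(\xi),\rho(\xi)):\xi\in\cP\}$ for the coordinatewise order. Then the monotone subroot of $Y$ is $M(h_1,\rho_1;\dots;h_m,\rho_m)$. Therefore
\[
HF_{\mathrm{conn}}(Y)\cong\bigoplus_{i=1}^{m}\F_{(h_i-1)}\Big(\frac{h_i-\rho_i}{2}\Big)\oplus\bigoplus_{i=1}^{m-1}\F_{(h_{i+1}-1)}\Big(\frac{h_{i+1}-\rho_i}{2}\Big).
\]
\end{theorem}

For even $p$ the monotone subroot is $M(N/4,N/4)$ and $HF_{\mathrm{conn}}$ vanishes \cite{KS20,KS22}, so all ASL spheres are now covered. Table~\ref{tab} gives some examples.

\begin{table}[htbp]
\begin{tabular}{|l|l|l|}\hline
$(p,q,r)$ & $\cP\setminus\{(N,0)\}$ & monotone subroot\\ \hline
$(5,8,13)$ & $(5,-2),(1,8)$ & $M(4,0;2,2)$\\ \hline
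$(7,10,23)$ & $(13,-2),(7,4),(1,10)$ & $M(6,0;4,4)$\\ \hline
$(19,34,43)$ & $(9,-2),(5,16),(1,34)$ & $M(18,0;12,2;6,6)$\\ \hline
$(99,169,239)$ & $(70,-2),(12,-12),(2,-70),(0,408)$ & $M(98,-2;96,0)$\\ \hline
\end{tabular}
\vskip\baselineskip
\caption{Some monotone subroots. The first two rows are $Y_2$ and $Z_3$.}\label{tab}
\end{table}

The first parameter $h_1$ is the $d$-invariant. Karakurt and \c{S}avk \cite{KS20} expressed it as the maximum of a quadratic function over a planar region, and Suzuki \cite{Suz} refined their formula. For recent work on $d$-invariants of other Brieskorn spheres, see \cite{HKNS}. The roots in Theorem~\ref{old} have at most two pairs of parameters. In general there is no bound.

\begin{corollary}\label{long}
For $n\ge1$, the ASL sphere $\Sigma(4n^2+2n-1,\,8n^2+2n-2,\,8n^2+6n-1)$ has monotone subroot $M(h_0,\rho_0;\dots;h_n,\rho_n)$, where
\[
h_0=4n^2+2n-2,\qquad h_j=(2n-j)(2n-j+1)\ \ (j\geq1),\qquad \rho_j=j(j+1).
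\]
Its connected Heegaard Floer homology has exactly $2n$ cyclic summands.
\end{corollary}

These computations have a limit as a source of summands. For odd $n$, the spheres $X_n$ and $Y_n$ have the same monotone subroot, and for even $p$ all the homomorphisms of \cite{DHST} vanish. We therefore construct new homomorphisms. Let $R(p,q,r)$ denote the Fintushel--Stern invariant \cite{FS85}. By \cite{NZ85}, it is positive exactly when the central weight of the plumbing graph of $\Sigma(p,q,r)$ is $-2$. This holds for every ASL sphere.

\begin{theorem}\label{upsilon}
To each oriented homology sphere $Y$ one can assign a continuous piecewise linear function $\Upsilon_Y\colon[0,\frac12)\to\R$, with finitely many pieces and integer slopes, such that:
\begin{enumerate}
\item $\Upsilon_Y$ is a homology cobordism invariant and $\Upsilon_{Y\#Y'}=\Upsilon_Y+\Upsilon_{Y'}$;
\item if $R(p,q,r)>0$, then $\Upsilon_{\Sigma(p,q,r)}(t)=\max\{0,\,t-\frac1{4pqr}\}$ on a neighborhood of $[0,\frac1{4pqr}]$.
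\end{enumerate}
\end{theorem}

Furuta \cite{F90} proved that Seifert fibered spheres with positive $R$-invariants and distinct products of multiplicities are linearly independent. For Brieskorn spheres, the same hypotheses give a splitting.

\begin{theorem}\label{cobordism}
Any family of Brieskorn spheres $\Sigma(p,q,r)$ with $R(p,q,r)>0$ and pairwise distinct products $pqr$ is a basis of a direct summand of $\Theta^3_\Z$. In particular, this holds for any family of ASL spheres with distinct products, whatever the parity of $p$.
\end{theorem}

The definition of $\Upsilon_Y$, and the use of its changes of slope to split off a summand, are modeled on the knot invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS17}. Here the Chern--Simons filtration replaces the Alexander filtration. This filtration underlies the non-additive invariants of Daemi \cite{Dae20} and of Nozaki, Sato and Taniguchi \cite{NST}; see also \cite{DISST}. Part (2) of Theorem~\ref{upsilon} uses a computation of Daemi. Additivity comes from a filtered form of Fukaya's connected sum theorem \cite{Fuk96}, \cite[Section 7.4]{Don02}; compare \cite[Theorem 3.10]{ADHLP} and, for knots, \cite{DS}. We derive the form that we need from the standard properties of the moduli spaces.

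\begin{corollary}\label{furuta}
For coprime $p,q\ge2$, the spheres $\{\Sigma(p,q,pqn-1)\}_{n=1}^\infty$ form a basis of a $\Z^\infty$ summand of $\Theta^3_\Z$.
\end{corollary}

\begin{proof}
They have $R=1$ \cite{FS85} and distinct products.
\end{proof}

\begin{corollary}\label{joint}
The spheres $\{X_n\}_{n\ge1}$, $\{Y_n\}_{n\ge2}$ and $\{Z_n\}_{n\ge1}$ together form a basis of a single summand of $\Theta^3_\Z$. (Note that $Y_1=X_1$.)
\end{corollary}

\begin{proof}
Write $a(\cdot)$ for the product of the multiplicities. We have $a(X_n)\le a(Y_n)<a(Z_n)<a(Y_{n+1})$, with equality only for $X_1=Y_1$. Order the spheres by $a$. A tie can occur only between some $X_n$ and one other sphere, and in that case we put $X_n$ second.

To $Y_n$ and $Z_n$ assign the jump of the slope of $\Upsilon$ at $1/4a(Y_n)$ and $1/4a(Z_n)$, respectively. By Theorem~\ref{upsilon}, this homomorphism is $1$ on the given sphere and $0$ on all earlier ones. To $X_n$ assign the homomorphism $f_n$ of \cite{DHST}. It is $\pm1$ on $X_n$. It vanishes on $X_k,Y_k,Z_k$ for $k<n$, by \cite{DHST} and \cite[proof of Theorem 1.3]{KS22}, and these include all earlier spheres. Only finitely many slope jumps and finitely many $f_n$ are nonzero on a given class. So Lemma~\ref{split} applies.
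\end{proof}

Lee and \c{S}avk \cite{LS} used the invariants of \cite{NST} to detect classes in the kernel of the homomorphism $\Theta^3_\Z\to\mathfrak I$ to the local equivalence group of \cite{HMZ18}. We obtain a summand there.

\begin{corollary}
The kernel of $\Theta^3_\Z\to\mathfrak I$ contains a $\Z^\infty$ summand of $\Theta^3_\Z$.
\end{corollary}

\begin{proof}
The classes $[Y_n]-[X_n]$, for odd $n\ge3$, lie in the kernel by Theorem~\ref{old}. They extend to a basis of the summand in Corollary~\ref{joint}.
\end{proof}

\begin{remark}
We have not removed the hypothesis on products from Theorem~\ref{cobordism}, and we do not know whether two different ASL spheres can have the same product. If they cannot, then the set of all ASL spheres is a basis of a summand.
\end{remark}

\subsection*{Organization}
Sections~\ref{sec:roots} and~\ref{sec:inst} collect the results that we quote about graded roots and instantons. In Section~\ref{sec:euclid} we study Euclidean sequences and prove Theorem~\ref{main} and Corollary~\ref{long}. In Section~\ref{sec:ups}, which is independent of Sections~\ref{sec:roots} and~\ref{sec:euclid}, we construct $\Upsilon$ and prove Theorems~\ref{upsilon} and~\ref{cobordism}.

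\section{Plumbings and Monotone Roots}\label{sec:roots}

\subsection{ASL Graphs}
We orient Brieskorn spheres as links of singularities. An ASL sphere bounds the following negative definite unimodular plumbing with $N=q+r$ vertices \cite{KS20}. Take a chain $A_{N-1}$ of vertices of weight $-2$, and join one more vertex $v_0$, of weight $-p$, to its $q$-th vertex.

If the weight of $v_0$ is lowered to $-q$, then the increments
\[
1+\lfloor i/q\rfloor+\lfloor i/r\rfloor-\lceil i/q\rceil
\]
of N\'emethi's tau function are nonnegative, so the graph becomes rational \cite[Sections 6 and 11]{Nem05}. Thus an ASL graph is almost rational with respect to $v_0$. We will use this vertex in place of the central one.

\subsection{Graded Roots}\label{graded}
Let $K$ be the canonical class. For an integer $k$, put
\begin{equation}\label{gk}
g(k)=\max\Big\{\tfrac14\big((K+2z)^2+N\big): z\text{ is an integral cycle with $v_0$-coefficient }k\Big\}.
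\end{equation}
Let $k_0$ be the $v_0$-coefficient of $-K$. By \cite[Section 9]{Nem05} and the reduction theorem \cite{LN15}, the graded root is described as follows. Its vertices in degree $a\in2\Z$ are the maximal intervals of integers in $[0,k_0]$ on which $g\ge a$. Its edges are given by inclusion. Its involution is $k\mapsto k_0-k$. In this normalization the top degree is $d(Y)$, and the associated $\F[U]$-module is $HF^-(Y)$ shifted up by $2$.

\subsection{Monotone Subroots and Connected Heegaard Floer Homology}\label{monotone}
The invariant vertices of a symmetric graded root form its \emph{stem}. Let $h_1>\dots>h_m\ge\rho_m>\dots>\rho_1$ be even integers. The root $M(h_1,\rho_1;\dots;h_m,\rho_m)$ has a stem with top degree $\rho_m$ and, for each $i$, a symmetric pair of branches that leave the stem in degree $\rho_i$ and end in degree $h_i$.

Dai and Manolescu \cite[Section 6]{DM17} extract the monotone subroot by walking down the stem and keeping a highest pair of branches whenever it reaches higher than everything kept before. Equivalently, attach to each vertex the pair consisting of its degree and the degree in which it meets the stem. The parameters of the monotone subroot are then the maximal such pairs. The monotone subroot determines the local equivalence class. By \cite[Theorem 1.16]{HHL}, $HF_{\mathrm{conn}}(Y)$ is the $U$-torsion of its module, shifted down by $1$ in our normalization.

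\section{Homology Cobordism Group and Instanton Moduli Spaces}\label{sec:inst}

\subsection{Summands}
\begin{lemma}\label{split}
Let $S_1,S_2,\dots\in\Theta^3_\Z$, and let $\psi_1,\psi_2,\dots\colon\Theta^3_\Z\to\Z$ be homomorphisms with $\psi_i(S_i)=\pm1$ and $\psi_i(S_j)=0$ for $j<i$. Suppose that only finitely many $\psi_i$ are nonzero on any given class. Then the $S_i$ form a basis of a direct summand.
\end{lemma}

\begin{proof}
The composite $\bigoplus_i\Z\to\Theta^3_\Z\to\bigoplus_i\Z$ given by $(S_i)$ and $(\psi_i)$ sends $e_j$ to $\pm e_j$ plus a combination of $e_1,\dots,e_{j-1}$. So it is an isomorphism.
\end{proof}

\subsection{Framed Moduli Spaces}\label{moduli}
Our references are \cite{Don02}, \cite{ME} and \cite[Sections 3 and 4]{DME}, and \cite[Section 2]{Dae20} for the energy estimates. Put $G=SO(3)$. Give a homology sphere $Y$ a base point, a metric and a small regular holonomy perturbation of the $SU(2)$ Chern--Simons functional.

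We take \emph{critical points} modulo gauge transformations of degree zero. Thus a critical point $\alpha$ has a Floer index $|\alpha|\in\Z$ and a real critical value. The deck transformation $y$ raises these by $8$ and $1$, and both are zero for the trivial connection $\theta$. The Chern--Simons values of flat connections form a closed discrete subset of $\R$, and the critical value of $\alpha$ is close to exactly one of them. We call that one the \emph{level} $\cs(\alpha)$. The framed connections over $\alpha$ form a $G$-orbit $O_\alpha$. It is a point if $\alpha=y^j\theta$, and is free otherwise.

For a disjoint union of two homology spheres, a critical point is a pair $(\alpha,\beta)$ modulo $(y\alpha,\beta)\sim(\alpha,y\beta)$. Indices and levels add, $O_{(\alpha,\beta)}=O_\alpha\times O_\beta$, and $\theta$ means $(\theta,\theta)$. The empty manifold has only the critical points $y^j\theta$.

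Call a connected cobordism $W\colon Y_-\to Y_+$ \emph{admissible} if $H_1(W;\Z)=H_2(W;\Z)=0$, the manifold $Y_-$ is empty or a homology sphere, and $Y_+$ consists of one or two homology spheres. We frame connections at a point of $W$ and transport the framing to the ends along fixed arcs. For small regular perturbations the following statements hold, where $m=|\alpha|-|\beta|\le7$.

\begin{itemize}
\item[(M1)] The unparametrized broken framed trajectories from $\alpha$ to $\beta$ on $\R\times Y$ form a compact oriented stratified-smooth $G$-space $\mathcal M(\alpha,\beta)$ of dimension $\dim O_\alpha+m-1$. It has equivariant endpoint maps to $O_\alpha$ and $O_\beta$. Its boundary is the union of the spaces $\mathcal M(\alpha,\gamma)\times_{O_\gamma}\mathcal M(\gamma,\beta)$, with the usual signs.
\item[(M2)] The broken framed instantons on an admissible $W$ form such a space $\mathcal M_W(\alpha,\beta)$, of dimension $\dim O_\alpha+m$. Its boundary is the union of the fiber products in which a trajectory has broken off at one end. The only reducible instanton on $W$ is the trivial connection. It is regular, and $\mathcal M_W(\theta,\theta)$ is one point.
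\item[(M3)] If one of these spaces is nonempty, then $\cs(\beta)\le\cs(\alpha)$.
\end{itemize}

In (M3), the critical value can rise across $W$ only by an error that tends to zero with the perturbations. Passing to levels removes this error.

Transversality and gluing do not depend on the number of ends, and three-ended cobordisms are the setting of \cite{Fuk96}. The range $m\le7$ does use that there is at most one \emph{incoming} end. In that case $O_\alpha$ is a single orbit, so the endpoint map to $O_\alpha$ is a submersion, and a nonempty regular moduli space has $m\ge0$. The number $m$ is additive under breaking and drops by at least $8$ under bubbling. Hence no bubbling occurs for $m\le7$.

\subsection{Geometric Chains}
For a compact manifold $O$, let $C_*(O)$ be the geometric chain complex with rational coefficients \cite[Section 4.1 and Appendix A]{DME}; see also \cite[Section 6]{ME}. Its chains are represented by smooth maps to $O$ from compact oriented stratified-smooth spaces, and its homology is $H_*(O;\Q)$. Pushforwards, cross products and fiber products with submersions are defined on chains, and the products satisfy the Leibniz rule. We use the complex without truncation in high degrees.

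\subsection{Flat Connections on Brieskorn Spheres}\label{flat}
Let $Y=\Sigma(p,q,r)$ and $\epsilon=1/(4pqr)$. We use two known results.
\begin{itemize}
\item[(B1)] \cite{FS90} The irreducible flat connections on $Y$ are nondegenerate, and their indices all have the same parity. Each has Chern--Simons invariant $\pm e^2\epsilon$ modulo $\Z$ for some integer $e$.
\item[(B2)] \cite[Theorem 6]{Dae20} If $R(p,q,r)>0$, then Daemi's invariant $\Gamma_Y(1)$ equals $\epsilon$.
\end{itemize}
By (B1), we may take small perturbations that vanish near the flat connections and create no new critical points. The level then drops strictly along every nonconstant trajectory. By the definition of $\Gamma_Y(1)$, (B2) provides a critical point $\alpha$ with $|\alpha|=1$ and $\cs(\alpha)=\epsilon$ for which the signed count of trajectories from $\alpha$ to $\theta$ is nonzero.

\section{Euclidean Sequences, Monotone Roots and Connected Homology}\label{sec:euclid}

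Fix an ASL sphere with $p$ odd. By \eqref{asl}, $q^2\equiv-qr\equiv1\pmod N$. Hence the lattice
\[
L=\{(x,y)\in\Z^2: y\equiv qx \bmod N\}
\]
is invariant under the swap $J(x,y)=(y,x)$. The peaks of the graded root will be governed by the coset $\cA=(N,0)+2L$, and its valleys by the coset $\cB=(N,N)+2L$. Both cosets are invariant under $-1$.

\subsection{The Graded Root of an ASL Sphere}
\begin{lemma}\label{formula}
We have $k_0=(p-2)N$. Put $x=2k-k_0$ and $H(x)=g(k)$. Then
\begin{align}
H(x)&=\frac{(N-|y|)^2-x^2}{4N}\quad\text{whenever }(x,y)\in\cA\text{ and }|y|\le N,\label{peak}\\
H(x)&=\min\Big\{\frac{s^2-x^2}{4N}:(x,s)\in\cB\Big\}.\label{valley}
\end{align}
\end{lemma}

\begin{proof}
Let $w$ be the class orthogonal to the chain with $w\cdot v_0=-1$. Since the graph is unimodular and the chain has determinant $\pm N$, we have $w^2=-N$. So the $v_0$-coefficient of $w$ is $N$. Since $K=-(p-2)w$, we get $k_0=(p-2)N$.

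A cycle $z$ with $v_0$-coefficient $k$ decomposes orthogonally as $\frac kNw+z'$. Here $z'$ runs through the class $\pm qk$ in $A_{N-1}^*/A_{N-1}\cong\Z/N$. Let $j\in[0,N]$ be congruent to $qk$. The least norm in that class is $j(N-j)/N$. Therefore
\[
4g(k)=N-\frac{x^2}{N}-\frac{4j(N-j)}{N}=\frac{(N-2j)^2-x^2}{N}.
\]
Since $p$ is odd, $(x,y)\in\cA$ if and only if $y\equiv2j\pmod{2N}$. Likewise, $(x,s)\in\cB$ if and only if $s\equiv 2j-N\pmod{2N}$. Both formulas follow.
\end{proof}

The involution is now $x\mapsto-x$. So for $x\ge0$, the vertex of degree $H(x)$ containing $x$ meets the stem in degree
\[
H_{\min}(x)=\min\{H(x'):|x'|\le x,\ x'\equiv N \bmod 2\}.
\]

\subsection{Indecomposable Vectors}
A \emph{decomposition} of $\zeta\in L$ is an expression $\zeta=\mu+\nu$, where $\mu$ and $\nu$ are nonzero vectors of $L$ in a common closed quadrant. In this situation $\mu-\nu\equiv\zeta \pmod{2L}$. Moreover, neither coordinate of $\mu-\nu$ is larger in absolute value than the corresponding coordinate of $\zeta$. The first part of the next lemma is a form of the classical Hirzebruch--Jung description of a planar lattice cone.

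\begin{lemma}\label{indec}
The indecomposable vectors in $\cA$ are exactly those of $\pm\cP$. Every other $\zeta\in\cA$ has a decomposition with $\|\mu-\nu\|_1<\|\zeta\|_1$.
\end{lemma}

\begin{proof}
Before its last step, the algorithm holds a basis $u,v$ of $L$, with $u$ in the open first quadrant and $v$ in the open fourth quadrant. The function $\det(v,\cdot)/N$ takes positive integer values on the nonzero lattice vectors of the closed first quadrant, and it equals $1$ at $u$. So $u$ is indecomposable, and similarly so is $v$. The vectors $(N,0)$ and $(0,N)$ are indecomposable because they generate the intersections of $L$ with the axes.

Conversely, list $(N,0)$, then the successive values of $u$, and then $(0,N)$. Each term is obtained from the previous one by subtracting the current $v$. So consecutive terms are bases of $L$, and the cones that they span cover the first quadrant. Hence that quadrant contains no other indecomposable vector. The fourth quadrant is treated in the same way.

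In the basis $(q,1),(N,0)$ of $L$, the first coefficient of $(x,y)$ is $y$. So a primitive vector lies in $\cA$ exactly when $y$ is even. This proves the first claim.

The inequality $\|\mu-\nu\|_1<\|\mu+\nu\|_1$ fails only if $\mu$ and $\nu$ lie on different axes. Then $\zeta=(aN,bN)$ with $ab\ne0$. Since $(0,N)\notin2L$, the points $(\pm N,\pm N)$ are not in $\cA$. Thus $|a|\ge2$ or $|b|\ge2$, and we may instead take $\nu$ to be a vector of length $N$ on the corresponding axis.
\end{proof}

The symmetry $J$ now allows us to find the valleys from the same list of vectors.

\begin{proposition}\label{merge}
For $\xi=(x,y)\in\cP$, we have $H(x)=h(\xi)$ and $H_{\min}(x)=\rho(\xi)$.
\end{proposition}

\begin{proof}
Both coordinates of $\xi$ are at most $N$ in absolute value, so the first equality is \eqref{peak}. For the second, note that $\cB=\xi-J\cA$. Since $H$ is even, \eqref{valley} gives
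\[
4N\,H_{\min}(x)=\min\big\{(y-\zeta_1)^2-(x-\zeta_2)^2:\ \zeta\in\cA,\ 0\le\zeta_2\le x\big\}.
\]
Choose a minimizer $\zeta$ with $\|\zeta\|_1$ least. By Lemma~\ref{indec}, it is enough to show that $\zeta$ is indecomposable.

Suppose not. Take a decomposition $\zeta=\mu+\nu$ as in Lemma~\ref{indec}, labeled so that $\mu_2\ge\nu_2\ge0$. Then $\zeta'=\mu-\nu$ lies in $\cA$ and satisfies $0\le\zeta'_2\le\zeta_2$. So $(x-\zeta_2')^2\ge(x-\zeta_2)^2$. Since $\zeta'$ is shorter than $\zeta$, it is not a minimizer, and therefore
\[
0>(y-\zeta_1)^2-(y-\zeta'_1)^2=4\nu_1(\mu_1-y).
\]
As $\mu_1\nu_1\ge0$, it follows that $y$ has the sign of $\nu_1$ and that $|\mu_1|<|y|$. We also have $0\le\mu_2\le x$. Hence $J\xi=\mu+(y-\mu_1,\,x-\mu_2)$ is a decomposition. Applying $J$ decomposes $\xi$, which contradicts Lemma~\ref{indec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~\ref{monotone}, we must find the maximal pairs $(H(x),H_{\min}(x))$, where $0\le x\le(p-2)N$ and $x\equiv N \bmod 2$. Given $x$, choose $(x,y)\in\cA$ with $|y|\le N$. Repeated use of Lemma~\ref{indec} gives $(x',y')\in\cP$ with $x'\le x$ and $|y'|\le|y|$. Then $H(x')\ge H(x)$ by \eqref{peak}, and clearly $H_{\min}(x')\ge H_{\min}(x)$. So every pair is dominated by one that comes from $\cP$. Proposition~\ref{merge} now gives the monotone subroot.

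To read off the torsion, descend the root. At each junction, all incoming branches except a highest one close off a cyclic summand. In degree $\rho_m$ this gives one summand with top degree $h_m$, which is zero if $h_m=\rho_m$. In degree $\rho_i$ with $i<m$ it gives two, with top degrees $h_i$ and $h_{i+1}$. The shift by $1$ yields the stated formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{long}]
Put $c=4n+1$, so that $N=c^2-4$. The first subtraction gives $(c,-2)$. Subtracting this vector $2n-1$ times from $(q,1)$ gives vectors with odd second coordinate, ending at $(c-2,c-2)$. Next comes $(2,-c)$, which is then subtracted $2n-1$ times. The sequence ends with $(1,-r)$ and $(0,\pm N)$. Hence $\cP$ consists of $(N,0)$ and
\[
\xi_j=(c-4j,\ 2jc-2),\qquad 0\le j\le n.
\]
Substitution in \eqref{hrho} gives $h(\xi_j)=h_j$. In the formula for $\rho(\xi_j)$, the only candidates are $(\pm N,0)$ and, if $j<n$, the vector $-\xi_0=(-c,2)$. The better of $(\pm N,0)$ gives $h_j$, and $-\xi_0$ gives $j(j+1)$. Since $h_0>\dots>h_n=n(n+1)$, we obtain $\rho(\xi_j)=j(j+1)$ for all $j$. These $n+1$ pairs are incomparable, and the first one dominates the pair of $(N,0)$. Now apply Theorem~\ref{main}.
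\end{proof}

\section{Filtered Complexes, the Upsilon Homomorphism and Summands}\label{sec:ups}

\subsection{Equivariant Instanton Complexes}
Let $\Lambda=\Q((y^{-1}))$. For a homology sphere $Y$, set
\[
V(Y)=\Big(\bigoplus_\alpha H_*(O_\alpha;\Q)\Big)\otimes_{\Q[y^{\pm1}]}\Lambda .
\]
An irreducible critical point contributes the class of a point, which we also call $\alpha$, and the fundamental class $\alpha'$. Both have index $|\alpha|$ and level $\cs(\alpha)$. Their \emph{degrees} are $\deg\alpha=|\alpha|$ and $\deg\alpha'=|\alpha|+3$, and $\deg y^j\theta=8j$. We call these elements \emph{generators}. Choosing one from each $y$-orbit gives a finite basis over $\Lambda$. The \emph{coefficient} of a generator in a vector always means a rational number.

Put $V(\emptyset)=\Lambda\theta$ and $V(Y\sqcup Y')=V(Y)\otimes_\Lambda V(Y')$. In the latter, indices, levels and degrees add. For $-Y$ we use the opposite perturbation. Its irreducible critical points $\bar\alpha$ satisfy $|\bar\alpha|=-3-|\alpha|$ and $\cs(\bar\alpha)=-\cs(\alpha)$.

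\begin{proposition}\label{complex}
Define $\chi\alpha=\alpha'$ and $\chi\alpha'=\chi\theta=0$.
\begin{enumerate}
\item $V(Y)$ has a $\Lambda$-linear differential $d=\chi+\tilde d$, where $\tilde d$ has degree $-1$. A matrix entry of $\tilde d$ is nonzero only if the two critical points are joined by a nonconstant broken trajectory. The vectors $d\theta$ and $d\alpha'$ are combinations of fundamental classes. If $|\alpha|=1$, the coefficient of $\theta$ in $d\alpha$ is, up to sign, the count of trajectories from $\alpha$ to $\theta$.
\item An admissible cobordism induces a $\Lambda$-linear chain map $F\colon V(Y_-)\to V(Y_+)$. Its components raise neither index nor level, and they change the degree by a nonnegative multiple of $4$. The coefficient of $\theta$ in $F(\theta)$ is $\pm1$.
\item For the cylinder $\emptyset\to Y\sqcup-Y$, we have
\[
F(\theta)=\pm\theta\otimes\theta+\sum_\alpha(\pm\alpha\otimes\bar\alpha'\pm\alpha'\otimes\bar\alpha)+E.
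\]
The sum is over the irreducible critical points modulo $y$, and $E$ is a combination of terms $\alpha'\otimes\bar\beta'$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: chains.} Let $B(Y)=\bigoplus_\alpha C_*(O_\alpha)$. We give each operator below a \emph{weight}, and weights add under composition.
\begin{itemize}
\item The boundary operator $\partial$ has weight $0$.
\item The operator $\sigma\mapsto\pm\sigma\times_{O_\alpha}\mathcal M(\alpha,\beta)$ has weight $|\alpha|-|\beta|$. Let $T$ be the sum of those of weight at most $7$.
\item The action $\chi$ of the fundamental chain of $G$ has weight $4$.
\end{itemize}
We work modulo weight $8$. Formally, we multiply an operator of weight $w$ by $z^w$ and work over $\Q[z]/(z^8)$. By (M1) and equivariance, $\partial+T+\chi$ squares to zero.

Define $B(Y\sqcup Y')$ in the same way, from chains on the products $O_\alpha\times O_\beta$. Here $T$ is the sum of the trajectory operators of the two factors, and $\chi=\chi_\Delta$ comes from the diagonal action. By (M2), fiber product with the spaces $\mathcal M_W(\alpha,\beta)$, in weight $|\alpha|-|\beta|$, is a chain map $B(Y_-)\to B(Y_+)$ modulo weight $8$. All these fiber products are taken with submersions. A term of weight $w$ raises the dimension of a chain by $w-1$ in a differential, and by $w$ in a chain map.

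\emph{Step 2: products.} The chains of $G\times G$ act on $B(Y\sqcup Y')$, and this action commutes with $T$ in the graded sense. Let $\chi_1$ and $\chi_2$ be given by $G\times1$ and $1\times G$. Since $G$ is a rational homology sphere, there is $\tau\in C_4(G\times G)$ with $\partial\tau=\chi_1+\chi_2-\chi_\Delta$. Give its action weight $4$. Modulo weight $8$, we have
\[
(\partial+T+\chi_\Delta)(1+\tau)=(1+\tau)(\partial+T+\chi_1+\chi_2).
\]
So the cross product followed by $1+\tau$ is a chain map
\[
\kappa\colon B(Y)\otimes_{\Q[y^{\pm1}]}B(Y')\to B(Y\sqcup Y').
\]
Its weight zero part induces the K\"unneth isomorphism on each product of orbits.

\emph{Step 3: passage to homology.} Choose a deformation retraction of each $C_*(O_\alpha)$ onto its homology, invariantly under $y$. Since $z$ is nilpotent, the homological perturbation lemma \cite{Cra} transfers the differentials and the chain maps to the spaces $\bigoplus_\alpha H_*(O_\alpha;\Q)$, modulo weight $8$. Each transferred term is a composite of the operators above with inclusions, projections and homotopies that do not change the critical point. The rule relating weight to dimension is preserved.

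The transfer of $\kappa$ is invertible, because its weight zero part is. We compose with its inverse when $Y_+$ is disconnected, so that the target of the cobordism map becomes the tensor product.

The homology of an orbit lies in dimensions $0$ and $3$. For a product of two orbits it lies in dimensions $0$, $3$ and $6$. A term of weight at least $8$ in $d^2$, for connected $Y$, would raise dimension by at least $6$. Such a term in $dF-Fd$ would raise it by at least $7$. All these terms therefore vanish. So we may set $z=1$, and we obtain honest complexes and chain maps.

\emph{Step 4: the stated properties.} For connected $Y$, only the weights $1$ and $4$ can occur in $d$. The only term that involves no trajectory is $\chi$. The other terms do not involve $\chi$, so they have degree $-1$, and the weight $1$ part counts isolated trajectories. The group $G$ acts freely on nonconstant trajectories. Hence every operator of positive weight in Steps 1 and 2 that starts at $\theta$, other than a cobordism map, has weight at least $4$. Since no term of $d$ lowers dimension, (1) follows.

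No operator raises index or level, by (M3). A term of $F$ preserves the degree unless it involves $\chi$ or $\tau$, in which case it raises the degree by $4$. The coefficient of $\theta$ in $F(\theta)$ has weight zero, so it counts $\mathcal M_W(\theta,\theta)$. This proves (2).

For (3), use translation invariant data on the cylinder. The vector $F(\theta)$ has components of weights $0$, $3$ and $6$. The trivial connection gives the first. The constant irreducible solutions form the diagonals of $O_\alpha\times O_{\bar\alpha}$. Nonconstant solutions lie in framed moduli spaces of dimension at least $4$, because $\R\times G$ acts freely on them. So the component of weight $3$ is the sum of the classes of the diagonals. The component of weight $6$ has dimension $6$, and it is $E$.
\end{proof}

The complexes $V$ are $\Z/4$-graded by degree. Filter them by index. This filtration is complete, and the associated graded differential is $\chi$, or $\chi\otimes1+1\otimes\chi$ for two components. Its homology is spanned by the $y^j\theta$, all of even degree, so the spectral sequence collapses. It follows that $H(V)$ is a line over $\Lambda$, in degree $0$ modulo $4$. Moreover, the classes represented in index at most $0$ form a free $\Q[[y^{-1}]]$-module of rank one.

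Call a generator of this module \emph{normalized}. Equivalently, a normalized class is represented by a cycle of index at most $0$ in which $\theta$ has nonzero coefficient. Tensor products of normalized classes are normalized. By Proposition~\ref{complex}(2), each map $F$ acts as $\pm1$ on the first page of the spectral sequence, so it preserves normalized classes.

\subsection{The Function $\Upsilon$}
For $0\le t<\frac12$ and a generator $g$, put
\[
\ell_t(g)=\cs(g)-\frac t4\deg g .
\]
Then $\ell_t(yg)=\ell_t(g)+1-2t$. Since $1-2t>0$, we may define $\ell_t(v)$, for a nonzero vector $v$, as the maximum of $\ell_t$ over the generators that occur in $v$. This is the logarithm of a non-archimedean norm. The dual space carries the dual norm, for which $\ell_t(g^*)=-\ell_t(g)$. For a homology class $\xi$, let $\ell_t(\xi)$ be the infimum of $\ell_t$ over the cycles representing it. We define
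\[
\Upsilon_Y(t)=-\ell_t(\xi_Y),\qquad \xi_Y\in H(V(Y))\text{ normalized}.
\]
Units of $\Q[[y^{-1}]]$ preserve $\ell_t$, so the choice of $\xi_Y$ does not matter.

The following facts are familiar for Floer--Novikov complexes; compare \cite{Ush}.

\begin{lemma}\label{norm}
Let $\xi\in H(V(Y))$ and $\eta\in H(V(Y'))$ be nonzero, and let $\xi^*\in H(V(Y)^*)$ satisfy $\xi^*(\xi)=1$.
\begin{enumerate}
\item The function $t\mapsto\ell_t(\xi)$ is continuous and piecewise linear on $[0,\frac12)$, with finitely many pieces and integer slopes.
\item We have $\ell_t(\xi\otimes\eta)=\ell_t(\xi)+\ell_t(\eta)$ and $\ell_t(\xi^*)=-\ell_t(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the part of $V(Y)$ of degree $0$ modulo $4$, with a fixed basis of generators. Let $I$ be the subspace of boundaries. For each subset $S$ of the basis that spans a complement of $I$, let $\pi_S$ be the projection onto that complement along $I$. The cycle $z_S=\pi_S(\xi)$ is well defined and represents $\xi$.

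Given $t$, take a term of largest norm in a generator of the top exterior power of $I$, and let $S$ consist of the basis vectors that do not occur in that term. By Cramer's rule, $\pi_S$ does not increase $\ell_t$. Hence $\ell_t(\xi)=\ell_t(z_S)$ for this $S$, and so $\ell_t(\xi)=\min_S\ell_t(z_S)$ for all $t$. Each $\ell_t(z_S)$ is a maximum of finitely many affine functions with integer slopes, one for the leading term of each coordinate. This proves (1).

For the same $t$ and $S$, choose a coordinate at which $z_S$ attains its norm. Compose $\pi_S$ with this coordinate and rescale. We obtain a cocycle $\varphi$ with $\varphi(z_S)=1$ and $\ell_t(\varphi)=-\ell_t(z_S)$. On the other hand, every cycle $z$ and cocycle $\psi$ with $\psi(z)=1$ satisfy $\ell_t(z)+\ell_t(\psi)\ge0$. So when equality holds, both have the least norm in their classes. Apply this to $(z_S,\varphi)$, and to the tensor product of such pairs for $\xi$ and $\eta$. This proves (2).
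\end{proof}

\begin{proposition}\label{hom}
For sufficiently small perturbations, $\Upsilon_Y$ is independent of all choices. It is a homology cobordism invariant, and it is additive under connected sums.
\end{proposition}

\begin{proof}
Since $t\ge0$, the maps of Proposition~\ref{complex}(2) do not increase $\ell_t$. They also preserve normalized classes. So a homology cobordism from $Y_-$ to $Y_+$ gives $\Upsilon_{Y_-}\le\Upsilon_{Y_+}$, and the reversed cobordism gives equality. Applied first to product cobordisms and then to arbitrary ones, this proves the first two claims.

The $3$-handle cobordism $Y\#Y'\to Y\sqcup Y'$ is admissible. Together with Lemma~\ref{norm}(2), it gives
\begin{equation}\label{sub}
\Upsilon_{Y\#Y'}\le\Upsilon_Y+\Upsilon_{Y'}.
\end{equation}

Contraction with the cycle $F(\theta)$ of Proposition~\ref{complex}(3) is a chain map $V(Y)^*\to V(-Y)$. Write it as $P+Q$, where $Q$ comes from $E$. The map $P$ matches the bases up to sign and is an isometry. The map $Q$ does not increase $\ell_t$. The composite $P^{-1}Q$ sends each $(\alpha')^*$ to a combination of the $\beta^*$ and kills the other basis vectors, so its square is zero. Hence $P+Q$ is an isometric isomorphism.

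The class of $F(\theta)$ is normalized, so it is a unit of $\Q[[y^{-1}]]$ times $\xi_Y\otimes\xi_{-Y}$. Thus $P+Q$ sends $\xi_Y^*$ to a normalized class. By Lemma~\ref{norm}(2), $\Upsilon_{-Y}=-\Upsilon_Y$. Now \eqref{sub} for $-Y$ and $-Y'$ is the reverse of \eqref{sub} for $Y$ and $Y'$.
\end{proof}

\subsection{Computations for Brieskorn Spheres}
\begin{proposition}\label{kink}
Let $Y=\Sigma(p,q,r)$ with $R(p,q,r)>0$, and let $\epsilon=1/(4pqr)$. Then $\Upsilon_Y(t)=\max\{0,t-\epsilon\}$ on a neighborhood of $[0,\epsilon]$.
\end{proposition}

\begin{proof}
Choose the perturbation as in Section~\ref{flat}. By (B1) and (B2), all irreducible critical points have odd index. So the point classes $\alpha$ have odd degree, while $\theta$ and the $\alpha'$ have even degree. Proposition~\ref{complex}(1) gives
\[
d\theta=d\alpha'=0,\qquad d\alpha=\alpha'+(U\alpha)'+D(\alpha)\theta .
\]
Here $U$ is an operator on the span of the point classes that lowers the index by $4$. The scalar $D(\alpha)$ is a rational multiple of $y^j$ if $|\alpha|=8j+1$, and is zero otherwise.

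The class of $\theta$ is normalized. Define a $\Lambda$-linear functional on the even part by
\[
\varphi(\theta)=1,\qquad \varphi(\alpha')=-\sum_{i\ge0}(-1)^iD(U^i\alpha)\in\Lambda.
\]
It vanishes on boundaries. Since the homology is a line, the even cycles representing $[\theta]$ are exactly the even vectors $v$ with $\varphi(v)=1$. The least norm of such a vector is attained at a multiple of a single basis vector.

In each $y$-orbit on which $\varphi(\alpha')\neq0$, choose the representative $\alpha$ for which the leading term of $\varphi(\alpha')$ is a constant. Then $|\alpha|=4k_\alpha-3$ for some $k_\alpha\ge1$, and $D(U^{k_\alpha-1}\alpha)\ne0$. Since $\deg\alpha'=4k_\alpha$, we find
\begin{equation}\label{max}
\Upsilon_Y(t)=\max\Big\{0,\ \max_\alpha\big(k_\alpha t-\cs(\alpha)\big)\Big\},
\end{equation}
where $\alpha$ runs through finitely many representatives. The critical point supplied by (B2) is one of them, and it contributes $t-\epsilon$.

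For any $\alpha$ in \eqref{max}, the nonvanishing of $D(U^{k_\alpha-1}\alpha)$ gives critical points $\alpha=\alpha_{k_\alpha},\dots,\alpha_1,\theta$ with strictly decreasing levels. By (B1), each level has the form $c\epsilon$, where $c$ is an integer congruent to $\pm e^2$ modulo $4pqr$. Reducing modulo $4$ shows that $c\ne2$. Hence $\cs(\alpha)\ge\epsilon$ if $k_\alpha=1$, and $\cs(\alpha)\ge(k_\alpha+1)\epsilon$ if $k_\alpha\ge2$. The terms of \eqref{max} of the first kind are at most $t-\epsilon$. Those of the second kind are negative on a neighborhood of $[0,\epsilon]$.
\end{proof}

We can now deduce the two remaining theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{upsilon}]
Combine Lemma~\ref{norm}(1), Proposition~\ref{hom} and Proposition~\ref{kink}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cobordism}]
List the spheres as $S_1,S_2,\dots$ so that their products satisfy $a_1<a_2<\cdots$. Let $\psi_i(Y)$ be the right derivative of $\Upsilon_Y$ at $t=1/(4a_i)$ minus its left derivative there. By Theorem~\ref{upsilon}, each $\psi_i$ is a homomorphism $\Theta^3_\Z\to\Z$, and only finitely many of them are nonzero on a given class. Part (2) of that theorem gives $\psi_i(S_i)=1$. For $j<i$, it shows that $\Upsilon_{S_j}$ vanishes near $1/(4a_i)$, so $\psi_i(S_j)=0$. Lemma~\ref{split} completes the proof.
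\end{proof}

\end{document}
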